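\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\newtheorem{main}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Absence of vacuum for collisional kinetic equations]{Absence of vacuum for the Landau and non-cutoff Boltzmann equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the space-inhomogeneous Landau and non-cutoff Boltzmann equations. For smooth periodic solutions we prove a pointwise lower bound which depends only on macroscopic upper bounds and on the total mass. No pointwise lower bound on the initial datum enters. Hence the no-vacuum hypothesis of the conditional regularity theory can be replaced by a lower bound on the total mass, with uniform constants. Without any pointwise upper bounds, we show that renormalized solutions are positive almost everywhere and that their vacuum set has Hausdorff dimension at most $15/4$ in space-time. Both results cover the Landau equation with Coulomb interaction.
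\end{abstract}
\maketitle

\section{Introduction}

Let $f=f(t,x,v)\ge0$, $v\in\R^3$, be a solution of
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=Q(f,f),
\end{equation}
and let $\rho=\int f\,dv$. The collision operator is one of the following.

(B) The Boltzmann operator without cutoff,
\[
Q(f,u)=\int_{\R^3}\int_{S^2}|v-v_*|^\gamma b(\theta)\big(f(v_*')u(v')-f(v_*)u(v)\big)\,d\sigma\,dv_* .
\]
Here $v'=\frac12(v+v_*+|v-v_*|\sigma)$, $v_*'=v+v_*-v'$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. We take $-3<\gamma<1$ and $0<s<1$. The function $b$ vanishes for $\theta>\pi/2$, and $c_b^{-1}\le\theta^{2+2s}b(\theta)\le c_b$ on $(0,\pi/2]$.

(L) The Landau operator,
\[
Q(f,u)=\operatorname{div}_v\big((a*f)\nabla_vu-u\operatorname{div}_v(a*f)\big),\qquad a(z)=|z|^\gamma(|z|^2I-z\otimes z),
\]
with $-3\le\gamma<1$. In this case we put $s=1$.

\medskip
{\bf Statement of the problem.} The regularity theory of large solutions of \eqref{eq} (see \cite{GIMV,HS,IS}) starts from the hypothesis that, at every $(t,x)$,
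\begin{equation}\label{hydro}
0<m_0\le\rho\le M_0,\qquad\int f|v|^2\,dv\le E_0,\qquad\int f\log f\,dv\le H_0 .
\end{equation}
The bound $\rho\ge m_0$ is the ellipticity condition for $Q(f,\cdot)$. It is expected that the equation produces this bound by itself, so that it can be replaced by a lower bound on the conserved total mass (see \cite{M2}). This is our first question. The second concerns the global weak solutions of \cite{V,AV1,AV2}, for which no part of \eqref{hydro} is known: how large can their vacuum set be?

Lower bounds for the inhomogeneous Boltzmann equation were obtained by Mouhot \cite{M1} and, for continuous data in convex domains, by Briant \cite{Br}. Imbert, Mouhot and Silvestre \cite{IMS} proved a Gaussian lower bound in case (B), assuming all of \eqref{hydro}. The closest results are due to Henderson, Snelson and Tarfulea, in \cite{HST1} for (L) and in \cite{HST2} for (B). They keep only upper bounds, but assume that the initial datum has a \emph{mass core}:
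\begin{equation}\label{core}
f(0,x,v)\ge\delta\quad\text{for }|x-x_0|<r,\ |v-v_0|<r .
\end{equation}
They then obtain lower bounds depending on $\delta$ and $r$. Every non-zero continuous datum has a core, so this removes $m_0$ from the continuation criterion for a fixed smooth solution. It does not give an estimate in terms of the total mass, because $\delta$ and $r$ are not controlled by macroscopic quantities. For the same reason, \eqref{core} is a hypothesis in the constructions of classical solutions from measurable data \cite{HST3,HST4,ST}.

\medskip
{\bf Main results.} Let $\T^3=\R^3/\mathbb Z^3$ and
\[
N_f(t,x,v)=\int f(t,x,v_*)|v-v_*|^{\gamma+2s}\,dv_* .
\]
By a smooth solution we mean a non-negative $C^\infty$ solution which, with all its derivatives, decays rapidly in $v$. No norm expressing this enters the estimates.

\begin{main}\label{th1}
Let $f$ be a smooth solution of \eqref{eq} on $[0,T]\times\T^3\times\R^3$. Suppose that for some $\Lambda\ge1$ and all $(t,x,v)$,
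\begin{gather}
\rho\le\Lambda,\qquad N_f\le\Lambda(1+|v|)^{(\gamma+2s)_+},\label{H1}\\
\iint f\,dx\,dv\ge\Lambda^{-1},\qquad\iint f\,(|v|^2+\log^+f)\,dx\,dv\le\Lambda.\label{H2}
\end{gather}
Then for all $\tau\in(0,T]$ and $R\ge1$ there is $c>0$, depending only on $\tau,R,\Lambda,\gamma,s,c_b$, such that
\[
f(t,x,v)\ge c\quad\text{for }\tau\le t\le T,\ x\in\T^3,\ |v|\le R .
\]
\end{main}

By the conservation laws and the $H$-theorem, \eqref{H2} is a condition on the initial datum. If $0\le\gamma+2s\le2$, then \eqref{H1} follows from the upper bounds on mass and energy in \eqref{hydro}. If $\gamma+2s<0$, it follows from a bound on $f(t,x,\cdot)$ in $L^1\cap L^p$ with $p>3/(3+\gamma+2s)$. The conclusion passes to weak limits. It therefore holds for solutions obtained by smooth approximation, under uniform bounds \eqref{H1}--\eqref{H2}, from data without a core, such as the indicator of a nowhere dense compact set of positive measure.

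Theorem \ref{th1} answers the first question. Together with \cite{IS} it gives the following estimate.

\begin{main}\label{th2}
Consider case {\rm(B)}, with a kernel as in \cite{IS}, $0<\gamma<1$ and $\gamma+2s\le2$. Let $f$ be a smooth solution on $[0,T]\times\T^3\times\R^3$ with total mass at least $m_0>0$, satisfying the three upper bounds in \eqref{hydro}. Then for every $\tau>0$, $n\ge0$ and every multi-index $j$,
\[
(1+|v|)^n|\partial_{t,x,v}^jf|\le C\quad\text{for }\tau\le t<T,
\]
where $C$ depends only on $\tau,n,j,m_0,M_0,E_0,H_0$ and the kernel.
\end{main}

The next theorem concerns the second question. It requires no pointwise bounds and no boundary conditions. Renormalized supersolutions are defined in Section \ref{s6}. They include the solutions with defect measure of \cite{V,AV1,AV2}.

\begin{main}\label{th3}
Let $\gamma+2s\le2$, let $I$ be an open interval and let $\Omega\subset\R^3$ be open and connected. Let $f$ be a renormalized supersolution in $I\times\Omega$ with $\int_\Omega\rho(t,x)\,dx>0$ for a.e.\ $t\in I$.
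\begin{enumerate}
\item[(i)] We have $f>0$ a.e. If $t\mapsto f(t)$ is weakly continuous in $L^1_{loc}$, then $f(t)>0$ a.e.\ in $\Omega\times\R^3$ for every $t\in I$.
\item[(ii)] The vacuum set
\[
\mathcal V=\Big\{y\in I\times\Omega:\ \liminf_{r\to0}r^{-4}\int_{B(y,r)}\rho\,dt\,dx=0\Big\}
\]
has Hausdorff dimension at most $15/4$.
\end{enumerate}
\end{main}

{\bf Method of proof.} The main step is to create a mass core from \eqref{H2}. We use De Giorgi's method with velocity averaging, as in \cite{GIMV}, but ellipticity is not given and has to be produced during the iteration. The difficulty is a mismatch of scales. The iteration is scale invariant in thin tubes around a single free trajectory, whereas ellipticity needs a set of velocities of fixed measure. Tubes with different velocities separate almost at once, so the iteration closes only if $\{f<k\}$ occupies a fraction $r^\alpha$ of each tube, where $r$ is the scale and $\alpha$ is large. Averaging lemmas give only a small $\alpha$. We show that most tubes spend half of their life crossing other good tubes, and that this improves $\alpha$ by a fixed factor. Finitely many repetitions then suffice.

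Once a core exists, we spread it by comparison arguments, following the scheme of \cite{HST1,HST2}. Theorem \ref{th3} rests on uniform estimates for $\eps/(f+\eps)$. A similar use of a truncated logarithm gives the elliptic strong maximum principle in \cite{BP}.

\medskip
{\bf Closing comments.} We do not prove that \eqref{H1} propagates, so Theorems \ref{th1} and \ref{th2} remain conditional on upper bounds. We do not claim that the exponent $15/4$ is optimal.

\section{Notation and standard estimates}

We write $y=(t,x)$, $X=\partial_t+v\cdot\nabla_x$ and $B_R=B(0,R)$. For functions of $v$, $\|u\|_{\dot H^s}$ is the Gagliardo seminorm if $s<1$ and $\|\nabla u\|_2$ if $s=1$. We set $[\varphi]_r=\sum_{j=0}^2r^j\|\nabla^j\varphi\|_\infty$.

\subsection{The collision operators}

Here $f=f(v)\ge0$. We have
\[
Q(f,u)=\LL_fu+(\cS*f)u,
\]
where $\cS$ is a non-negative multiple of $|z|^\gamma$, or of $\delta_0$ if $\gamma=-3$. In case (L), $\LL_fu=(a*f):\nabla^2u$. In case (B), the cancellation lemma and Carleman's representation (see \cite{ADVW,S}) give
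\begin{gather*}
\LL_fu(v)=\mathrm{p.v.}\int\KK_f(v,w)\big(u(v+w)-u(v)\big)\,dw,\\
\KK_f(v,w)=\KK_f(v,-w)\asymp|w|^{-3-2s}\int_{\{p\perp w,\ |p|\ge|w|\}}f(v+p)|p|^{\gamma+2s+1}\,dp .
\end{gather*}
We recall that
\begin{equation}\label{planes}
\int_{S^2}\int_{\{p\perp\omega\}}F(p)\,dp\,d\omega=2\pi\int_{\R^3}F(p)|p|^{-1}\,dp .
\end{equation}
Hence $\int_{S^2}\KK_f(v,l\omega)\,d\omega\le Cl^{-3-2s}N_f(v)$. In both cases it follows that
\begin{equation}\label{upper}
|\LL_f\varphi(v)|\le CN_f(v)\,r^{-2s}[\varphi]_r,\qquad r>0 .
\end{equation}

The weak form of $Q$ is
\begin{equation}\label{weak}
\int Q(f,u)\varphi\,dv=\int u\,\TT_f\varphi\,dv,\qquad\TT_f\varphi(v)=\int f(v_*)\TT\varphi(v,v_*)\,dv_* .
\end{equation}
With $z=v-v_*$, we have $\TT\varphi=|z|^\gamma\int b(\theta)(\varphi(v')-\varphi(v))\,d\sigma$ in case (B), and $\TT\varphi=a(z):\nabla^2\varphi(v)-4|z|^\gamma z\cdot\nabla\varphi(v)$ in case (L). Moreover,
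\begin{equation}\label{Tphi}
|\TT\varphi|\le C[\varphi]_r\big(r^{-2s}|z|^{\gamma+2s}+r^{-1}|z|^{\gamma+1}\mathbf 1_{\{|z|\le r\}}\big).
\end{equation}
This is clear in case (L). In case (B), we use Taylor's formula for $\theta\le r/|z|$ and the supremum norm for larger $\theta$. Here $|v'-v|=|z|\sin(\theta/2)$, and the azimuthal mean of $v'-v$ is $-z\sin^2(\theta/2)$.

\begin{lemma}\label{L2}
If $\int f\le M$, $N_f\le M$ on $B(v_0,2)$ and $0<r\le1$, then
\[
\|\TT_f\varphi\|_{L^2(B(v_0,r))}\le CMr^{3/2-2s}[\varphi]_r .
\]
\end{lemma}

\begin{proof}
Let $\gamma>-3$. Only the second term in \eqref{Tphi} needs an argument. For either sign of $\gamma+2s$ we have $\int_{B(v_0,2r)}f\le CMr^{-\gamma-2s}$. By the Cauchy--Schwarz inequality,
\[
\int_{B(v_0,r)}\Big(\int_{|z|\le r}f(v_*)|z|^{\gamma+1}dv_*\Big)^2dv\le M\int_{B(v_0,2r)}f\,dv_*\int_{B_r}|z|^{\gamma+2-2s}dz\le CM^2r^{5-4s}.
\]
This gives the claim. If $\gamma=-3$, the first order part of $\TT_f\varphi$ is $4\nabla N_f\cdot\nabla\varphi$, and $M-N_f$ is non-negative and subharmonic on $B(v_0,2)$. Caccioppoli's inequality gives $\int_{B(v_0,r)}|\nabla N_f|^2\le CM^2r$.
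\end{proof}

Let $\Gamma_f(u)=\LL_f(u^2)-2u\LL_fu$. It equals $\int\KK_f(v,w)(u(v+w)-u(v))^2dw$ in case (B), and $2(a*f)\nabla u\cdot\nabla u$ in case (L).

\begin{lemma}\label{coer}
Suppose that $G=\{v\in B_R:f\ge\lambda\}$ has measure at least $1/R$, where $\lambda>0$. Then every Lipschitz $u\ge0$ vanishing outside $B_R$ satisfies
\[
\|u\|_{\dot H^s}^2\le C_R\int\big(\lambda^{-1}\Gamma_f(u)+u^2\big)\,dv .
\]
In case (L), $a*f\ge\lambda C_R^{-1}I$ on $B_R$.
\end{lemma}

\begin{proof}
Since $\Gamma_f\ge\lambda\Gamma_{\mathbf 1_G}$, we may take $f=\mathbf 1_G$ and $\lambda=1$. Its mass is bounded below, and its moments and entropy are bounded above, in terms of $R$. In case (B) the assertion is then the coercivity estimate of \cite{ADVW} (see also \cite{CS}). In case (L), $(a*f)\xi\cdot\xi=\int_G|z|^\gamma|z\times\xi|^2dv_*$, and half of $G$ lies outside a cylinder of radius $c_R$ around the line $v+\R\xi$.
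\end{proof}

\subsection{Velocity averages}

The following lemma is of the classical type \cite{DLM}. We prove it because we need the right-hand side to be linear in the measures.

\begin{lemma}\label{aver}
Let $m\in\mathbb N$ and $0<2\beta<1/(m+2)$. Suppose that $u\in L^2(\R^4\times\R^3)$, $|u|\le1$ and $Xu=\sum_{|j|\le m}\partial_v^j(\mu_j+g_j)$, with finite measures $\mu_j$ and $g_j\in L^2$. Then for $\chi\in C_c^\infty(B_R)$,
\[
\Big\|\int u\chi\,dv\Big\|_{H^\beta(\R^4)}^2\le C\|\chi\|_{C^m}^2A,\qquad A=\|u\|_2^2+\sum_j\big(\|\mu_j\|+\|g_j\|_2^2\big),
\]
where $C=C(m,\beta,R)$.
\end{lemma}

\begin{proof}
Let $\|\chi\|_{C^m}=1$, $\bar u=\int u\chi\,dv$ and $\mathbf v=(1,v)$. For $r\le1$, let $\phi_r$ be a Littlewood--Paley kernel on $\R^4$ at frequency $1/r$, and put $\ell=r^{(m+1)/(m+2)}$. We convolve the identity
\[
u(y,v)=\frac1\ell\int_0^\ell u(y-l\mathbf v,v)\,dl+\int_0^\ell\Big(1-\frac l\ell\Big)Xu(y-l\mathbf v,v)\,dl
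\]
with $\phi_r$ and integrate it against $\chi$. We have
\[
\int_{B_R}\min\big(1,|\ell\zeta\cdot\mathbf v|^{-2}\big)\,dv\le\frac C{\ell|\zeta|},\qquad\zeta\in\R^4 .
\]
By Plancherel's theorem, the first term therefore has squared $L^2$ norm at most $C(r/\ell)\|u\|_2^2$. In the second term we move $\partial_v^j$ onto the kernel $\chi(v)\int_0^\ell(1-l/\ell)\phi_r(y-l\mathbf v)\,dl$. The resulting kernels have $L^1_y$ norm at most $C\ell(\ell/r)^m=Cr/\ell$, uniformly in $v$.

Thus $\phi_r*\bar u=u_1+u_2$ with $\|u_1\|_2^2+\|u_2\|_1\le Cr^{1/(m+2)}A$. Since $|\phi_r*\bar u|\le C$,
\[
\|\phi_r*\bar u\|_2^2\le\|\phi_r*\bar u\|_2\|u_1\|_2+C\|u_2\|_1 .
\]
Hence $\|\phi_r*\bar u\|_2^2\le Cr^{1/(m+2)}A$. We multiply by $r^{-2\beta}$ and sum over dyadic $r$.
\end{proof}

\section{Barriers and a superlinear estimate}

In this section and the next two, $f$ is as in Theorem \ref{th1}, extended periodically in $x$. Constants may depend on $\Lambda,\gamma,s,c_b$ and on parameters already fixed, but not otherwise on $f$. From the equation we use only $Xf\ge\LL_ff$.

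\begin{definition}
A \emph{barrier} on a time interval $J=[t_0,t_1]$ is a function $g\in C_b^2(J\times\R^3\times\R^3)$ such that the set $\{g>0\}$ is bounded and $Xg\le\LL_fg$ on this set.
\end{definition}

If $g$ is a barrier, so is $kg-\delta$ for $k>0$, $\delta\ge0$. Put $u=(g-f)_+$. Where $u>0$ we have $Xu\le\LL_f(g-f)\le\LL_fu$. Hence, almost everywhere,
\begin{equation}\label{sub}
X(u^2)+\Gamma_f(u)\le\LL_f(u^2)\le Q(f,u^2).
\end{equation}
Since $\int Q(f,u^2)\,dv=0$, we obtain for $t<t'$ in $J$
\begin{equation}\label{energy}
\iint u^2(t')\,dx\,dv+\int_t^{t'}\!\!\iint\Gamma_f(u)\le\iint u^2(t)\,dx\,dv .
\end{equation}
In particular, if $f\ge g$ at time $t_0$, then $f\ge g$ on $J$.

Fix a smooth $q:\R^3\to[0,2]$, constant outside $B_2$, with $q(w)=|w|^2$ on $B_1$ and $q\ge1$ elsewhere. By \eqref{upper}, there is $C_0\ge1$ such that
\begin{equation}\label{bar}
g=1-q\Big(\frac{x-x_0-(t-t_0)w}{\ell_x}\Big)-q\Big(\frac{v-v_0}{\ell_v}\Big)-K(t-t_0)
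\end{equation}
is a barrier for $t\ge t_0$ whenever
\begin{equation}\label{slope}
K\ge C_0\Big(\frac{|v_0-w|+\ell_v}{\ell_x}+\frac{(1+|v_0|+\ell_v)^{(\gamma+2s)_+}}{\ell_v^{2s}}\Big).
\end{equation}

Given $R\ge1$, we introduce the set on which Lemma \ref{coer} applies:
\[
\NN_\lambda=\big\{y:\ |\{v\in B_R:f(y,v)\ge\lambda\}|\ge1/R\big\}.
\]

\begin{proposition}\label{gain}
Let $0<r\le1$, $h=r^{1+2s}$ and $|v_0|\le R$. Let $g\le1$ be a barrier on $J=[t_0,t_1]$, where $|J|\le r^{2s}$, and let $g\le0$ for $|v-v_0|\ge Rr$. Put $u=(g-f)_+$ and suppose that $(hr)^{-3}\iint u^2(t_0)\le e$. Then, with $C=C(R)$, the following hold.
\begin{enumerate}
\item[(i)] If $r=1$, $v_0=0$ and $\chi\in C_c^\infty(B_R)$, then $\|\mathbf 1_J\int u^2\chi\,dv\|_{H^{1/13}}^2\le Ce\|\chi\|_{C^4}^2$.
\item[(ii)] Let $\kappa=s/78$. If $e,\delta,\lambda\in(0,1]$, then for every measurable $\Sigma\subset J\times\R^3$,
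\[
\frac1{r^{2s}(hr)^3}\int_\Sigma\int(u-\delta)_+^2\,dv\,dy\le Ce^\kappa\Big(\frac e{\lambda\delta^2}+\frac{|\Sigma\setminus\NN_\lambda|}{r^{2s}h^3}\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We substitute $t=t_0+r^{2s}\tilde t$, $x=r^{2s}\tilde tv_0+h\tilde x$, $v=v_0+r\tilde v$. Then $r^{2s}X=\tilde X$ is the transport operator in the new variables. All norms and measures in this proof refer to these variables.

By \eqref{sub}, $\tilde X(u^2)=\mathcal G-\mu$, where $\mathcal G=r^{2s}Q(f,u^2)$ and $\mu\ge r^{2s}\Gamma_f(u)$. Integration shows that $\mu$ has mass at most $e$. By \eqref{weak}, Lemma \ref{L2} and the embedding $H^4\subset C_b^2$,
\[
\|\mathcal G(\tilde y,\cdot)\|_{H^{-4}}\le C\|u^2(\tilde y,\cdot)\|_2 .
\]
So $\|\mathcal G\|_{L^2H^{-4}}^2\le Ce$ by \eqref{energy}. Extending $u^2$ by zero outside $J$ adds to $\tilde X(u^2)$ two measures of mass at most $e$. Thus Lemma \ref{aver} applies to $\mathbf 1_Ju^2$ with $m=4$, $\beta=1/13$ and $A\le Ce$. This proves (i).

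It also shows that $z=\int u^2\,d\tilde v$ satisfies $\int z^{52/25}\le Ce^{26/25}$, by Sobolev's inequality in $\R^4$. Put $\vartheta=e^{1/52}$ and split $\Sigma$ into three parts. First,
\[
\int_{\{z>\vartheta\}}z\le C\vartheta^{-27/25}e^{26/25}=C\vartheta e .
\]
Second, the part of $\Sigma\setminus\NN_\lambda$ where $z\le\vartheta$ contributes at most $\vartheta$ times its measure. Third, where $z\le\vartheta$ we have $|\{\tilde v:u>\delta\}|\le\vartheta\delta^{-2}$. The H\"older and Sobolev inequalities then give
\[
\int(u-\delta)_+^2\,d\tilde v\le C(\vartheta\delta^{-2})^{2s/3}\|u\|_{\dot H^s}^2 .
\]
After rescaling, Lemma \ref{coer} and \eqref{energy} yield
\[
\int_{\NN_\lambda}\|u\|_{\dot H^s}^2\,d\tilde y\le C\iint r^{2s}\big(\lambda^{-1}\Gamma_f(u)+u^2\big)\,d\tilde v\,d\tilde y\le\frac{Ce}\lambda .
\]
Since $\vartheta\le\vartheta^{2s/3}=e^\kappa$, the three bounds prove (ii).
\end{proof}

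The next lemma estimates $|\Sigma\setminus\NN_\lambda|$ from information near many velocities.

\begin{lemma}\label{count}
Let $W\subset B_{R-1}$ with $|W|\ge2/R$, let $A\subset\R^3$, $0<l\le1$, and fix $t$. Suppose that for every $v_0\in W$,
\[
|\{(x,v)\in A\times B(v_0,l):f(t,x,v)<\lambda\}|\le\eta l^3 .
\]
Then $|\{x\in A:(t,x)\notin\NN_\lambda\}|\le\eta$.
\end{lemma}

\begin{proof}
The function $\psi=|B_l|^{-1}\mathbf 1_W*\mathbf 1_{B_l}$ satisfies $0\le\psi\le\mathbf 1_{B_R}$ and $\int\psi=|W|$. By assumption,
\[
\int_A\int\psi\mathbf 1_{\{f<\lambda\}}\,dv\,dx\le\eta|W|/|B_1| .
\]
If $(t,x)\notin\NN_\lambda$, the inner integral is at least $|W|-1/R\ge|W|/2$.
\end{proof}

\section{Creation of a mass core}

We now show that $f$ is bounded below on some ball of definite size. This is the central step of the paper.

\begin{proposition}\label{pcore}
For every $\tau_0\in(0,T]$ there are $\varrho_1,k_1\in(0,1]$ and $R\ge1$, independent of $f$, with the following property. For some $(t_1,x_1,v_1)$ with $[t_1,t_1+\varrho_1]\subset[0,\tau_0]$ and $|v_1|\le R$,
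\[
f\ge k_1\quad\text{on }[t_1,t_1+\varrho_1]\times B(x_1,\varrho_1)\times B(v_1,\varrho_1).
\]
\end{proposition}

\begin{proof}
We use a small parameter $r$, fixed at the very end, and write $h=r^{1+2s}$, $\ell=r^s$. Constants do not depend on $r$. The symbol $o(\cdot)$ refers to $r\to0$ and is uniform in $f$.

\medskip
{\bf Step 1.} We find $k_0,\alpha_0>0$ and $R\ge1$ such that for all small $r$ there are a cube $Y\subset[0,\tau_0/2]\times\R^3$ of side $\ell$ and a set $V\subset B_{R-1}$, with $|V|\ge4/R$, satisfying
\begin{equation}\label{base}
|\{(y,v):y\in Y,\ \operatorname{dist}(v,V)\le r,\ f(y,v)<k_0\}|\le r^{2\alpha_0}|Y| .
\end{equation}

By \eqref{H2}, there are $R_0,\mu_0>0$ such that $\int_{\T^3}\int_{B_{R_0}}\min(f,\frac12)\ge\mu_0$ at every time. Take the barrier \eqref{bar} with $t_0=0$, $x_0=v_0=w=0$, $\ell_x=4$ and $\ell_v=4(R_0+3)$. Put
\[
P=[0,\min(\tau_0/2,1/(4K))]\times[-\tfrac12,\tfrac12]^3 .
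\]
On $P\times B_{R_0+3}$ we have $\frac12\le g\le1$. Hence, with $u=(g-f)_+$, the function $F=g^2-u^2$ satisfies there
\begin{equation}\label{F}
\tfrac12\min(f,\tfrac12)\le F\le\min(2f,1).
\end{equation}
Let $\Pi$ denote averaging over the cubes of a grid of side $\ell$ in $\R^4$, and let $P_\ell$ be the union of the cubes contained in $P$. By Proposition \ref{gain}(i) and the fractional Poincar\'e inequality,
\begin{equation}\label{Pi}
\Big\|(1-\Pi)\int F\chi\,dv\Big\|_{L^1(P_\ell)}\le C\ell^{1/13}\|\chi\|_{C^4},\qquad\chi\in C_c^\infty(B_{R_0+3}).
\end{equation}

Choose a smooth $\chi_0$ with $\mathbf 1_{B_{R_0}}\le\chi_0\le\mathbf 1_{B_{R_0+1}}$ and put $M=\int F\chi_0\,dv$. The function $M$ is bounded and its mean over $P$ is at least $\mu_0/2$. So $P'=P_\ell\cap\{\Pi M\ge\mu_0/4\}$ has measure at least $c>0$. Let $P''=P'\cap\{M\ge\mu_0/8\}$. By \eqref{Pi}, $|P'\setminus P''|\le C\ell^{1/13}$. By \eqref{F}, Lemma \ref{coer} applies on $P''$ with fixed constants. Hence \eqref{energy} gives
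\[
\int_{P''}\|u^2\|_{\dot H^s}^2\,dy\le4\int_{P''}\|u\|_{\dot H^s}^2\,dy\le C .
\]

Let $F^\eps$ be the mollification of $F$ in $v$ at scale $\eps=\ell^{1/104}$. The last estimate shows that $F-F^\eps$ has norm at most $C\eps^s$ in $L^1(P''\times B_{R_0+2})$. The mollifier has $C^4$ norm $C\eps^{-7}$, so by \eqref{Pi}, $(1-\Pi)F^\eps$ has norm at most $C\eps$ in $L^1(P'\times B_{R_0+2})$. Therefore $F-\Pi F^\eps$ has norm at most $C\eps^s$ in the latter space. Consequently some grid cube $Y\subset P'$ satisfies
\[
\int_Y\int_{B_{R_0+2}}|F-\bar F|\,dv\,dy\le C\eps^s|Y|,\qquad\bar F(v)=\frac1{|Y|}\int_YF^\eps\,dy .
\]
On $B_{R_0+2}$ we have $0\le\bar F\le1$ and $|\nabla\bar F|\le C/\eps$. Also $\int\bar F\chi_0\ge\mu_0/8$ for small $r$.

Define $k_0$ by $4k_0|B_{R_0+1}|=\mu_0/16$, and let $V=\{v\in B_{R_0+1}:\bar F\ge4k_0\}$. Then $|V|\ge\mu_0/16$, which determines an admissible $R$. Since $r/\eps\to0$, we have $\bar F\ge3k_0$ within distance $r$ of $V$. On the other hand, $F<2k_0$ where $f<k_0$. Chebyshev's inequality gives \eqref{base} for any $0<\alpha_0<s^2/208$.

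\medskip
{\bf Step 2.} We improve the exponent. For $\varrho,k\in(0,1]$ put
\[
d_{\varrho,k}(t,x,v)=(hr)^{-3}\big|\{(x',v')\in B(x,\varrho h)\times B(v,\varrho r):f(t,x',v')<k\}\big| .
\]
We claim that for every $\alpha>0$ there are $\varrho,k\in(0,1]$, independent of $r$ and $f$, such that
\begin{equation}\label{Pa}
\big|\{(y,v)\in Y\times V:d_{\varrho,k}(y,v)>r^\alpha\}\big|=o(|Y|).
\end{equation}
By \eqref{base} and Fubini's theorem, the integral of $d_{1,k_0}$ over the points of $Y\times V$ with $\operatorname{dist}(y,\partial Y)>h$ is at most $Cr^{2\alpha_0}|Y|$. Since $h=o(\ell)$, this gives \eqref{Pa} for $\alpha_0$. It is therefore enough to show that \eqref{Pa} for $(\alpha,\varrho,k)$ implies \eqref{Pa} for $((1+\kappa/2)\alpha,\varrho/4,k/4)$.

Call $(y,v)\in Y\times V$ \emph{good} if $d_{\varrho,k}(y,v)\le r^\alpha$. Call $y\in Y$ \emph{rich} if $W_y=\{v:(y,v)\text{ is good}\}$ has measure at least $|V|/2$. By \eqref{Pa}, the points of $Y$ which are not rich have measure $o(|Y|)$. If $(t,x)$ is rich, Lemma \ref{count} gives
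\begin{equation}\label{rich}
|\{x'\in B(x,\varrho h):(t,x')\notin\NN_k\}|\le Cr^\alpha h^3 .
\end{equation}

For $(t_0,x_0,v_0)\in Y\times V$, take the barrier \eqref{bar} with $w=v_0$, $\ell_x=\varrho h$ and $\ell_v=\varrho r$. By \eqref{slope} we may choose $K=Cr^{-2s}$ with $C\ge1$. Put $\Delta=1/(4K)$, $J=[t_0,t_0+\Delta]$ and $x(t)=x_0+(t-t_0)v_0$. Assume that
\begin{equation}\label{vgood}
(t_0,x_0,v_0)\text{ is good and }J'=\{t\in J:(t,x(t))\text{ is rich}\}\text{ has measure}\ge\Delta/2 .
\end{equation}
We apply Proposition \ref{gain}(ii) to $u=(kg-f)_+$, with $e=r^\alpha$, $\delta=k/4$, $\lambda=k$ and
\[
\Sigma=\{(t,x):t\in J',\ |x-x(t)|<\varrho h\}.
\]
By \eqref{rich}, $|\Sigma\setminus\NN_k|\le Cr^\alpha r^{2s}h^3$. Moreover, $\iint(u-k/4)_+^2\,dx\,dv$ is non-increasing in time, because $kg-k/4$ is a barrier. Hence
\[
(hr)^{-3}\iint(u-k/4)_+^2(t_0+\Delta)\,dx\,dv\le Cr^{(1+\kappa)\alpha}.
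\]
At time $t=t_0+\Delta$ we have $g\ge5/8$ on $B(x(t),\varrho h/4)\times B(v_0,\varrho r/4)$. On this set, $f<k/4$ implies $u-k/4\ge k/8$. Thus, for small $r$,
\[
d_{\varrho/4,k/4}(t_0+\Delta,x_0+\Delta v_0,v_0)\le Cr^{(1+\kappa)\alpha}\le r^{(1+\kappa/2)\alpha}.
\]

It remains to count. For $0\le l\le\Delta$, the map $(t,x,v)\mapsto(t+l,x+lv,v)$ preserves measure. It moves only a set of measure $o(|Y|)$ out of $Y\times V$, since $\Delta=o(\ell)$. By Fubini's theorem and Chebyshev's inequality, \eqref{vgood} holds on $Y\times V$ outside a set of measure $o(|Y|)$. The images of these points under the map with $l=\Delta$ again cover $Y\times V$ up to measure $o(|Y|)$. The claim is proved.

\medskip
{\bf Step 3.} We run a De Giorgi iteration for many velocities at once. Apply \eqref{Pa} with $\alpha=2/\kappa$, choose a rich point $(t_0,x_0)$, and let $W=W_{(t_0,x_0)}$. For $v_0\in W$ we now take \eqref{bar} with $w=0$, $\ell_x=\varrho h$, $\ell_v=\varrho r$ and $K=C/h$, where $C\geq1$. These barriers have a common profile in $(t,x)$:
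\[
g_{v_0}=H(t,x)-q\Big(\frac{v-v_0}{\varrho r}\Big),\qquad H=1-q\Big(\frac{x-x_0}{\varrho h}\Big)-K(t-t_0).
\]
For $n\ge0$ put $a_n=\frac12(1-2^{-n})$, $T_n=t_0+(1-2^{-n})/(8K)$, $J_n=[T_n,T_{n+1}]$ and
\[
u_{n,v_0}=\big(k(g_{v_0}-a_n)-f\big)_+,\qquad e_n=\sup_{v_0\in W}(hr)^{-3}\iint u_{n,v_0}^2(T_n)\,dx\,dv .
\]
Then $e_0\le r^{2/\kappa}$, and $(e_n)$ is non-increasing by \eqref{energy}. With $\delta=k2^{-n-2}$ we have $u_{n+1,v_0}=(u_{n,v_0}-\delta)_+$. For $t\in J_n$ this function vanishes unless $(t,x)$ lies in
\[
\Sigma=\{(t,x):t\in J_n,\ H(t,x)>a_{n+1}\}.
\]

Let $\lambda=k2^{-n-4}$ and $l=2^{-n-2}\varrho r$. If $(t,x)\in\Sigma$ and $|v-v_0|\le l$, then $k(g_{v_0}-a_n)\ge3\lambda$, so $f<\lambda$ implies $u_{n,v_0}\ge\lambda$. For each $t\in J_n$ and $v_0\in W$, the set of such $(x,v)$ with $f<\lambda$ therefore has measure at most
\[
\lambda^{-2}e_n(hr)^3\le C^{n+1}e_nh^3l^3 .
\]
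By Lemma \ref{count}, $|\Sigma\setminus\NN_\lambda|\le C^{n+1}e_nh^3|J_n|$. Since $c2^{-n}r\le|J_n|r^{-2s}\le1$, Proposition \ref{gain}(ii) and \eqref{energy} give
\[
e_{n+1}\le C^{n+1}r^{-1}e_n^{1+\kappa}.
\]
Hence $e_n\to0$ provided that $e_0\le cr^{1/\kappa}$. This holds for small $r$, and we now fix such an $r$, also requiring $1/K\le\tau_0$.

By \eqref{energy}, $f\ge k(g_{v_0}-\frac12)$ for $t\ge t_0+1/(8K)$ and $v_0\in W$. In particular, $f\ge k/8$ when
\[
\frac1{8K}\le t-t_0\le\frac1{4K},\qquad|x-x_0|\le\frac{\varrho h}4,\qquad|v-v_0|\le\frac{\varrho r}4 .\qedhere
\]
\end{proof}

\section{Pointwise lower bounds}

In this section we spread the core, first in velocity and then in space.

\begin{lemma}\label{spread}
Suppose that $f\ge k$ on $[t_1,t_1+\varrho]\times B(x_1,\varrho)\times B(v_1,\varrho)$, where $k,\varrho\in(0,1]$ and $|v_1|\le R_1$. Then for every $R_2$ there is $k'=k'(k,\varrho,R_1,R_2)>0$ such that $f\ge k'$ on $\{t_1+\varrho\}\times B(x_1,\varrho/2)\times B_{R_2}$.
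\end{lemma}

\begin{proof}
\emph{Case} (L). Fix $x_*\in B(x_1,\varrho/2)$. Put $R_3=R_1+R_2+1$, $t_*=t_1+\varrho$ and $t_0=t_*-\varrho/(16R_3)$. Let $\zeta_0$ be smooth and non-increasing, equal to $1$ on $(-\infty,\varrho/4]$ and to $0$ on $[\varrho/2,\infty)$. Then $\zeta=\zeta_0(|x-x_*|+2R_3(t-t_0))$ is smooth on $[t_0,t_*]$, and $X\zeta\le0$ for $|v|\le2R_3$.

Let $\sigma(t)$ be affine with $\sigma(t_0)=\varrho^2$ and $\sigma(t_*)=R_3^2$, and put $\psi=1-|v-v_1|^2/\sigma$. Where $\zeta,\psi>0$, Lemma \ref{coer} and \eqref{H1} give $\lambda I\le a*f\le CI$ with a fixed $\lambda>0$. There,
\[
(\partial_t-\LL_f)(\sigma^{-n}\psi^3)\le\sigma^{-n-1}\psi\big[-n\dot\sigma\psi^2+(3\dot\sigma+C)\psi-24\lambda(1-\psi)\big].
\]
For large $n$ the bracket is negative for all $\psi\in[0,1]$. So $g=k\zeta(\varrho^2/\sigma)^n\psi_+^3$ is a barrier, and $g\le f$ at time $t_0$. Evaluating it at $(t_*,x_*)$ proves the lemma in this case.

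\emph{Case} (B). Suppose that $f\ge k$ on $[t_*-\eta,t_*]\times B(x_*,\eta)\times D$, where $D=B(v_1,l)$ and $\eta\le1$. We show that $f(t_*,x_*,\cdot)\ge c>0$ on $B(v_1,\frac65l)$. The lemma follows by applying this a fixed number $n$ of times with $\eta=\varrho/(2n)$.

If $|v-v_1|<\sqrt2\,l$, there are orthogonal vectors $w,p$ with $0<|w|<|p|$ and $v+w,v+p\in D$. By the lower bound for $\KK_f$ and compactness,
\[
\int_{\{v+w\in D\}}\KK_f(v,w)\,dw\ge c_1>0\quad\text{for }|v-v_1|\le\tfrac54l .
\]
Let $0\le\zeta\le1$ be smooth, supported in $B(x_*,\eta)\times B(v_1,\frac54l)$ and equal to $1$ on $\{x_*\}\times B(v_1,\frac65l)$. For $\eps\le k/2$ put $g=\eps(t-t_*+\eta)\zeta$ and $u=(g-f)_+$. For $x\in B(x_*,\eta)$ we have $g-f\le u-\frac k2\mathbf 1_D$. So, where $u>0$,
\[
Xu\le\LL_f(g-f)+C\eps\le\LL_fu-\tfrac12kc_1+C\eps .
\]
For small $\eps$, \eqref{sub} and \eqref{energy} therefore hold for $u$. Since $u=0$ at time $t_*-\eta$, we get $f\ge g$.
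\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The hypotheses are invariant under time translation. It is therefore enough to bound $f(T,\cdot,\cdot)$ when $T\le\tau$ is a fixed number so small that the barrier \eqref{bar} with $v_0=w=0$, $\ell_x=1$, $\ell_v=2R$ has $KT\le1/4$.

Apply Proposition \ref{pcore} with $\tau_0=T/2$, and put $t_0=t_1+\varrho_1$. Let $|x_2-x_1|\le1$ and $\Delta\in(0,T/2]$. Consider \eqref{bar} with
\[
x_0=x_1,\qquad v_0=w=\frac{x_2-x_1}\Delta,\qquad\ell_x=\frac{\varrho_1}2,\qquad\ell_v=\frac{\ell_x}{8C_0\Delta}.
\]
By \eqref{slope}, its slope $K'$ can be chosen with
\[
K'\Delta\le\tfrac18+C\Delta^{1+2s-(\gamma+2s)_+}.
\]
The exponent is positive because $\gamma<1$. We fix $\Delta$ so that $K'\Delta\le1/4$.

By Lemma \ref{spread}, $f\ge k_2$ on $\{t_0\}\times B(x_1,\ell_x)\times B_{2/\Delta}$. Comparison with $k_2g$ gives $f\ge k_2/2$ on
\[
[t_0+\Delta-\varrho_2,t_0+\Delta]\times B(x_2,\varrho_2)\times B(v_0,\varrho_2)
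\]
for a fixed $\varrho_2>0$. By Lemma \ref{spread} again, $f(t_0+\Delta,x_2,\cdot)\ge k_3$ on $B_{2R}$. By periodicity this holds for every $x_2$. Comparison with $k_3$ times the barrier from the first paragraph now gives $f(T,x,v)\ge k_3/2$ for all $x$ and $|v|\le R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The assumptions imply \eqref{H1} and \eqref{H2} with $\Lambda$ depending only on $m_0,M_0,E_0,H_0$. By Theorem \ref{th1}, $\rho\ge c$ for $t\ge\tau/2$, so all of \eqref{hydro} holds there with controlled constants. For $\gamma>0$ and $\gamma+2s\le2$, \cite[Theorem 1.2]{IS} states that a smooth periodic solution satisfying \eqref{hydro} obeys the asserted bounds after any positive time. Its constants depend only on that time, on $n$, $j$, the kernel and the constants in \eqref{hydro}.
\end{proof}

\section{Zeros of renormalized supersolutions}\label{s6}

We now drop \eqref{H1} and \eqref{H2}. Let $\gamma+2s\le2$ and $U=I\times\Omega$. Let $f\ge0$ be such that $\int(1+|v|^2)f\,dv\in L^1_{loc}(U)$. For bounded $u$ we define $Q(f,u)$ by \eqref{weak}. The next lemma shows that this is possible.

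\begin{lemma}\label{meas}
There is a locally finite measure $\nu$ on $U\times\R^3$ such that for all $\varphi\in C_c^\infty(U\times\R^3)$,
\[
\iiint f(y,v_*)|\TT\varphi|\,dv_*\,dv\,dy\le\sum_{j=0}^2\int|\nabla_v^j\varphi|\,d\nu .
\]
\end{lemma}

\begin{proof}
With $z=v-v_*$, we have
\begin{equation}\label{loc}
\int_{B_R}\big(|z|^{\gamma+2s}+|z|^{\gamma+1}\mathbf 1_{\{|z|\le1\}}\big)\,dv\le C_R(1+|v_*|^2).
\end{equation}
This settles case (L). In case (B) we repeat the proof of \eqref{Tphi} with $r=1$, writing the Taylor remainder in integral form. This bounds $|\TT\varphi|$ by positive integrals of $|\varphi|$, $|\nabla\varphi|$ and $|\nabla^2\varphi|$, and so defines $\nu$. All terms but one evaluate $\varphi$ or its derivatives within distance $1$ of $v$, and their mass is locally finite by \eqref{loc}.

The remaining term is the integral of $|\varphi(v')|$ over $\theta>1/|z|$. For fixed $v_*$ we use the change of variables of the cancellation lemma \cite{ADVW},
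\[
\iint F(v',|z|,\theta)\,d\sigma\,dv=\iint F\Big(v,\frac{|z|}{\cos(\theta/2)},\theta\Big)\frac{d\sigma\,dv}{\cos^3(\theta/2)} .
\]
Since $\theta\le\pi/2$, this term is also controlled by \eqref{loc}.
\end{proof}

For $\eps>0$ let $Z_\eps=\eps/(f+\eps)$ and $\Phi(f)=1-Z_\eps$. Following \cite{AV1,AV2}, the renormalized collision term is
\[
\Phi'(f)Q(f,f):=Q(f,\Phi(f))+\big(f\Phi'(f)-\Phi(f)\big)\,\cS*f+D_\eps ,
\]
where, in cases (B) and (L) respectively,
\[
D_\eps=\int\KK_f(v,w)\frac{(Z_\eps(v+w)-Z_\eps(v))^2}{Z_\eps(v+w)}\,dw,\qquad D_\eps=\frac{2(a*f)\nabla_vZ_\eps\cdot\nabla_vZ_\eps}{Z_\eps}.
\]
In case (L), $a*f$ is locally uniformly positive definite in $v$ whenever $\rho(y)>0$. Local integrability of $D_\eps$ thus includes the statement that $Z_\eps(y,\cdot)\in H^1_{loc}$ for a.e.\ $y$.

\begin{definition}
We call $f$ a \emph{renormalized supersolution} in $U$ if, for every $\eps>0$, $D_\eps\in L^1_{loc}$ and $X\Phi(f)\ge\Phi'(f)Q(f,f)$ in the sense of distributions on $U\times\R^3$.
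\end{definition}

Since $Q(f,1)=\cS*f\ge0$, a renormalized supersolution satisfies
\begin{equation}\label{Z}
XZ_\eps+D_\eps\le Q(f,Z_\eps)-\big(Z_\eps+f\Phi'(f)\big)\,\cS*f\le Q(f,Z_\eps).
\end{equation}
So $\mu_\eps=Q(f,Z_\eps)-XZ_\eps$ is a positive measure, and $\mu_\eps\ge D_\eps$. Testing with a cutoff function and using Lemma \ref{meas} and $0\le Z_\eps\le1$, we see that the mass of $\mu_\eps$ on any compact set is bounded uniformly in $\eps$.

The next dichotomy is familiar for the Boltzmann equation with cutoff (see \cite{L}). In case (B) our proof uses the cones of \cite{S} and a growth of balls as in \cite{CS}.

\begin{lemma}\label{dich}
For a.e.\ $y\in U$, either $\rho(y)=0$ or $f(y,\cdot)>0$ a.e.
\end{lemma}

\begin{proof}
By Fatou's lemma, for a.e.\ $y$ we have $\liminf_n\int_{B_R}D_{1/n}(y,v)\,dv<\infty$ for all $R$. Fix such a $y$ with $\rho(y)>0$, and let $E=\{v:f(y,v)>0\}$. Note that $Z_\eps\to\mathbf 1_{E^c}$. Below, $R$ is large enough that $|E\cap B_R|>0$.

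In case (L), a subsequence of $Z_{1/n}$ is bounded in $H^1(B_R)$. Hence $\mathbf 1_{E^c}\in H^1(B_R)$, so this function is constant, and therefore zero.

In case (B), the quotient in $D_\eps$ tends to $\infty$ when $v\notin E$ and $v+w\in E$. By Fatou's lemma,
\begin{equation}\label{miss}
\int_{\{v+w\in E\}}\KK_f(v,w)\,dw=0\quad\text{for a.e. }v\notin E .
\end{equation}
Choose $r_0$ with $|B_{r_0}|\le|E\cap B_R|/2$. For $v\in B_R$, let $P(\omega)$ be the area of the set
\[
\{p\perp\omega:\ |p|\ge r_0,\ v+p\in E\cap B_R\}.
\]
Then $P\le\pi R^2$, and $\int P\,d\omega\ge c>0$ by \eqref{planes}. So the symmetric set $\mathcal C_v=\{P>0\}$ has measure at least some $\mu>0$ independent of $v$. We have $\KK_f(v,l\omega)>0$ for $\omega\in\mathcal C_v$ and $0<l\le r_0$.

Let $D$ be a ball of radius $l\le r_0/3$ with $2D\subset B_R$. If $\eta=\eta(\mu)$ is small and $v\in(1+\eta)D$, then all lines through $v$, except for a set of directions of measure at most $\mu/2$, cut a chord of length at least $c(\mu)l$ from $D$. After decreasing $\eta$, the cone $v+\R\mathcal C_v$ thus covers more than a fraction $\eta$ of $D$. By \eqref{miss},
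\[
|D\setminus E|\le\eta|D|\quad\Longrightarrow\quad|(1+\eta)D\setminus E|=0 .
\]
Let $O$ be the union of all open balls which are contained in $E$ up to a null set. The implication, applied at a density point of $E$, shows that $O\ne\emptyset$. If $O\ne\R^3$, some point of $\partial O$ is touched by arbitrarily small balls contained in $O$. This contradicts the implication. Hence $|E^c|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
(i) By Lemma \ref{dich}, $Z_\eps\to Z_0=\mathbf 1_{\{\rho=0\}}$ a.e. Since $Z_0(y)f(y,v_*)=0$ a.e., Lemma \ref{meas} and dominated convergence give
\begin{equation}\label{lim}
\iiint Z_\eps(y,v)f(y,v_*)|\TT\varphi|\,dv_*\,dv\,dy\to0
\end{equation}
for every test function $\varphi$. By \eqref{Z}, $\partial_tZ_0+v\cdot\nabla_xZ_0\le0$. As $Z_0$ does not depend on $v$ and $v\in\R^3$ is arbitrary, $\nabla_xZ_0=0$. Since $\Omega$ is connected, $Z_0$ depends only on $t$. The mass is positive for a.e.\ $t$, so $Z_0=0$, that is, $f>0$ a.e.

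Now fix $0\le\phi\in C_c^\infty(\Omega\times\R^3)$ and put $\Theta_\eps(t)=\iint Z_\eps\phi\,dx\,dv$. Then $\Theta_\eps\to0$ in $L^1_{loc}(I)$. By \eqref{Z} and \eqref{lim}, $\Theta_\eps'\le k_\eps$ in distributions, where $k_\eps\to0$ in $L^1_{loc}(I)$. Hence the essential supremum of $\Theta_\eps$ over any compact subinterval of $I$ tends to zero. If $f$ is weakly continuous in time, then $\Theta_\eps$ is lower semicontinuous, because $\eps/(f+\eps)$ is convex in $f$. So $\Theta_\eps(t)\to0$ for every $t\in I$, and $f(t)>0$ a.e.

(ii) Let $U'\Subset U$ be open. Choose a cutoff function $0\le\psi\le1$ in $C_c^\infty(U\times\R^3)$ equal to $1$ on $U'\times B_1$, and $0\le\chi\in C_c^\infty(B_1)$ with $\int\chi=1$. By Lemma \ref{meas} and the bound on $\mu_\eps$, the distribution $X(\psi Z_\eps)$ is a sum of $v$-derivatives, of order at most two, of measures with uniformly bounded mass. By Lemma \ref{aver} with $m=2$, the functions $z_\eps=\int\psi Z_\eps\chi\,dv$ are bounded in $H^\beta(\R^4)$ for every $\beta<1/8$. By (i), $z_\eps\to0$ in $L^2$. By interpolation, $z_\eps\to0$ in each of these spaces.

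Write $z_\eps=G_\beta*\phi_\eps$, where $G_\beta$ is the Bessel kernel and $\|\phi_\eps\|_2\to0$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. On $U'$ we have $z_\eps\ge1-\|\chi\|_\infty\rho/\eps$. Hence, at every point of $\mathcal V\cap U'$,
\[
1\le\mathcal Mz_\eps\le G_\beta*\mathcal M\phi_\eps .
\]
Since $\|\mathcal M\phi_\eps\|_2\to0$, the set $\mathcal V\cap U'$ has zero $(\beta,2)$ Bessel capacity. Such a set has Hausdorff dimension at most $4-2\beta$ (see \cite[Section 5.1]{AH}). We let $\beta\to1/8$ and exhaust $U$.
\end{proof}

\end{document}
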